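\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,tcolorbox}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Plant}{\textsc{Plant}}

\title{Hardness of Semirandom Planted Clique\\ from Worst-Case Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Much of the evidence for computational-statistical gaps rests on the planted clique conjecture, which is not known to follow from any standard worst-case assumption. To our knowledge this has been so even in the semirandom model of Feige and Kilian, where the edges leaving the clique are random and an adversary controls the edges that do not touch it.

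We prove worst-case-based lower bounds in this model at edge density $1/2$. For every clique size $100\log^2 n\le k\le n^{o(1)}$ we obtain:
\begin{itemize}
\item[$\circ$] Superpolynomial hardness: No polynomial-time algorithm finds a $k$-clique unless \textsc{Clique} has a randomized fixed-parameter algorithm. Under the randomized exponential time hypothesis (ETH), time $n^{\Omega(\log n/\log k)}$ is necessary.
\item[$\circ$] A tight tradeoff between time and samples: Given $N$ independent graphs with the same planted clique, where $\log k\le N\le\log n$, the time complexity under randomized ETH is $n^{\Theta(\log n/N)}$. One sample is enough information-theoretically, while polynomial time takes $\Theta(\log n)$ samples.
\end{itemize}
The lower bounds hold even if the adversary only adds edges among $n^{\eps}$ vertices and leaves the planted clique unique. They do not cover the whole conjectured range $k\ll\sqrt n$: for $k=n^{\gamma}$ they give time $n^{\Omega(1/\gamma)}$.
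\end{abstract}

\section{Introduction}

This paper asks whether the difficulty of finding a planted clique can be explained by worst-case complexity. In the planted clique problem~\cite{Jer92,Kuc95}, a clique $S$ on $k$ random vertices is added to the random graph $G(n,1/2)$. Once $k$ exceeds a constant multiple of $\log n$, the clique can be found in time $n^{O(\log n)}$. All known polynomial-time algorithms need $k=\Omega(\sqrt n)$~\cite{AKS98,KM26}. Why should it be hard to find a clique of size $\log^{10}n$, or $2^{\sqrt{\log n}}$?

\paragraph{Existing evidence and its form.} There are lower bounds against restricted algorithms, such as statistical query algorithms~\cite{FGR17} and sum-of-squares relaxations~\cite{BHK19}. Hardness against all algorithms is simply conjectured, and the conjecture is the starting point for lower bounds across high-dimensional statistics~\cite{BR13,MW15,BB20}. ETH does imply hardness for worst-case relatives of the problem, such as finding a dense subgraph in a graph that has a large clique~\cite{BKRW17,Man17}. In those instances, however, the edges leaving the clique are not random.

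\paragraph{Is the semirandom problem provably hard?} Feige and Kilian~\cite{FK01} introduced a model that keeps exactly this randomness. Each pair in the \emph{cut} between $S$ and its complement is an edge independently with probability~$p$. An adversary may delete cut edges, and it sets all pairs outside $S$ as it likes. The task is to find a $k$-clique. At $p=1/2$, a line of work~\cite{CSV17,MMT20,BKS23} has led to polynomial-time algorithms for $k\ge n^{1/2+\eps}$. Without deletions, $k\ge\sqrt n\,\mathrm{polylog}\,n$ suffices~\cite{BBKS24,GW25}.

Much less is known about lower bounds. Feige and Kilian proved $\mathsf{NP}$-hardness when $k(1-p)$ is below $\ln n$. In that regime many outside vertices are adjacent to all of $S$, and the adversary builds a hard instance on them. At $p=1/2$ this argument is available only for $k=O(\log n)$. Feige and Grinberg~\cite{FG20} proved $\mathsf{NP}$-hardness in a different model, where the adversary chooses the location of the clique, again for $p$ close to $1$. Steinhardt~\cite{Ste17} showed that for $k\ll\sqrt n$ the adversary can add decoy cliques, so that $S$ cannot be identified. His bound is information-theoretic and does not address the time needed to find some $k$-clique.

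The obstacle is that a reduction does not know where its clique is. It must nevertheless make the $k(n-k)$ pairs leaving that clique look like fair coin flips.

\section{This Work}

We overcome this obstacle for all subpolynomial clique sizes above $100\log^2n$. The method adapts an idea that Blanc, Koch, Strassle, and Tan~\cite{BKST25} used to obtain tradeoffs in PAC learning from $\mathsf{NP}$-hardness. Table~\ref{table} places the result among earlier ones.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|}
\hline
Regime & Hardness from worst-case assumptions\\ \hline\hline
$k(1-p)$ below $\ln n$ & \cite{FK01}\\ \hline
$p=1/2$ and $100\log^2n\le k\le n^{o(1)}$ & \textbf{This work} (Theorem~\ref{thm:intro})\\ \hline
$\log^2n\le k(1-p)\le n^{o(1)}$, $p\ge 1/2$, $k\le n^{1-\eps}$ & \textbf{This work} (Theorem~\ref{thm:dense})\\ \hline
$p=1/2$ and $k=n^{\gamma}$ with $\gamma<1/2$ & Time $n^{\Omega(1/\gamma)}$ here; superpolynomial is open\\ \hline
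\end{tabular}
\caption{Lower bounds for finding a $k$-clique in the semirandom model.}
\label{table}
\end{table}

\subsection{A tradeoff for semirandom planted clique}

We allow the algorithm $N$ \emph{samples}: independent graphs of density $1/2$ that share one planted clique, each edited by the adversary. The usual problem is the case $N=1$.

\begin{tcolorbox}[colback=white,arc=1mm,boxrule=0.25mm]
\begin{theorem}[Informal; the precise version is Theorem~\ref{thm:formal}]\label{thm:intro}
Let $100\log^2n\le k\le n^{o(1)}$.
\begin{enumerate}[label=(\roman*)]
\item \textbf{Upper bound.} With $N$ samples, a $k$-clique can be found in time $n^{O(1+\log n/N)}$.
\item \textbf{Lower bound.} Under randomized ETH, finding one takes time $n^{\Omega(\log n/(N+\log k))}$.
\end{enumerate}
Part (ii) holds even against an adversary that only adds edges among $n^{\eps}$ vertices outside the clique, and never creates a second $k$-clique.
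\end{theorem}
\end{tcolorbox}

Part (i) is the folklore algorithm that guesses a few vertices of the clique. Part (ii) is our contribution.

\paragraph{Some choices of parameters.} For one sample and $k=\log^{10}n$, the lower bound is $n^{\Omega(\log n/\log\log n)}$, against an upper bound of $n^{O(\log n)}$. For $k=2^{\sqrt{\log n}}$ it is $n^{\Omega(\sqrt{\log n})}$. Once $N\ge\log k$, the two exponents agree up to a constant factor. From that point on, the exponent of the optimal running time is inversely proportional to the number of samples.

\subsection{Corollary: The threshold for polynomial time}

An assumption weaker than ETH is enough to locate the point where the problem becomes easy.

\begin{tcolorbox}[colback=white,arc=1mm,boxrule=0.25mm]
\begin{corollary}\label{cor:threshold}
Assume that \textsc{Clique} has no randomized fixed-parameter algorithm, and let $100\log^2n\le k\le n^{o(1)}$. Semirandom planted clique is solvable in polynomial time with $\Omega(\log n)$ samples, and is not solvable in polynomial time with $o(\log n)$ samples.
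\end{corollary}
\end{tcolorbox}

Having $N$ samples is equivalent to having one graph with $p=2^{-N}$. In these terms, the problem is easy for $p\le n^{-\Omega(1)}$ and hard for $n^{-o(1)}\le p\le1/2$.

\subsection{Extensions to other settings}

\paragraph{Approximation.} For $k\le2^{o(\sqrt{\log n})}$, it is hard even to find a clique of size $100\log^2n$ (Theorem~\ref{thm:approx}).

\paragraph{Large cliques with dense cuts.} For $k\le n^{1-\eps}$, we extend hardness from the range $k(1-p)<\ln n$ of Feige and Kilian to $k(1-p)\le n^{o(1)}$ (Theorem~\ref{thm:dense}).

\paragraph{Gaussian submatrices.} In the semirandom version of submatrix localization with signal strength $\lambda$, polynomial time requires $\lambda=\Omega(\sqrt{\log n})$ when $k=n^{o(1)}$. This is the level at which entrywise thresholding starts to work (Theorem~\ref{thm:gauss}).

\section{Technical Overview}

\paragraph{The idea we start from.} In~\cite{BKST25}, the target of a learning problem is an error-correcting encoding of an $\mathsf{NP}$ witness. The reduction does not know the witness, so it cannot label examples correctly. But a learner with $m$ samples sees only $m$ labels, and guessed labels are all correct with probability $2^{-m}$. The reduction therefore need not produce a valid instance. It needs only a fair chance that the few samples it produces agree with one.

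Applied directly to planted clique, this would mean guessing about $kn$ bits. We instead arrange that the witness constrains only a few bits at each vertex. The $n$ vertices then act as parallel guesses.

\subsection{A graph whose cliques are thin}

Call a clique \emph{$t$-thin} if every vertex outside it has at most $t$ neighbors in it. We reduce from constraint satisfaction with $t$ variables to a graph $H$ in which every solution gives a $t$-thin $k$-clique. The size $k$ can be far larger than $t$.

The solution is encoded as a bivariate polynomial of degree less than $t$ in each variable. A vertex is a guess for the restrictions of this polynomial to four lines, and two vertices are adjacent when their guesses agree at crossing points. The correct guesses form the clique. A wrong guess is wrong at all but $t-1$ points of some line, so it has fewer than $t$ correct neighbors.

Graphs of local guesses go back to~\cite{FGLSS96}. Checking rows of a bivariate polynomial against columns is standard in verifiable secret sharing~\cite{BGW88} and low-degree testing~\cite{PS94}. Algebraic graphs with controlled common neighborhoods were used for parameterized hardness by Lin~\cite{Lin18}. The property we add to this toolkit is thinness.

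\subsection{A thin cut can pass for a random one}

The reduction places a random copy of $H$ on top of a random graph. The cut of the clique is now biased, because each wrong vertex of $H$ has up to $t$ forced edges into the clique. Across $N$ samples, this fixes up to $tN$ bits.

In a truly random cut, a given vertex has these bits with probability at least $2^{-tN}$. If $tN\le\eps\log n$, many vertices have them by chance. The adversary, who is unbounded and so knows the solution, picks one such vertex for each wrong vertex of $H$. It then adds the rest of $H$ without touching the clique. We show that the reduction generates each typical outcome of this process with at least half of its true probability. Hiding a hard instance in a chance occurrence within a random graph also underlies the reductions of~\cite{FK01,FG20}. Thinness is what makes it possible at density $1/2$.

The graph $H$ has about $k^{O(t)}$ vertices, and hiding it needs $tN=O(\log n)$. We can therefore take $t$ of order $\log n/(N+\log k)$, which is the exponent in Theorem~\ref{thm:intro}.

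\subsection{Why the reduction does not prove too much}

When $tN\gg\log n$, no vertex has the required edges by chance and the argument fails. It has to fail there, because of Theorem~\ref{thm:intro}(i). The adversary is also essential. The rest of $H$ is much too dense to occur in a random graph, so our result does not imply the planted clique conjecture itself.

\section{Discussion and Future Work}

The main remaining question is whether a worst-case assumption implies superpolynomial hardness at $p=1/2$ and $k=n^{\gamma}$, for some fixed $\gamma>0$. Thin cliques cannot give this. If a clique of size $n^\gamma$ is $O(\log n)$-thin, then $O(1/\gamma)$ random vertices of it are likely to have no common neighbor outside it, and exhaustive search finds it in polynomial time. A second question is the exact exponent for $N<\log k$, where our bounds differ by a factor of $O(\log k/N)$.

\section{Preliminaries}

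\paragraph{Notation.} Logarithms are base $2$, and $n$ is always sufficiently large. Parameters such as $k$ and $N$ are functions of $n$ computable in time $\poly(n)$, and all $o(\cdot)$ terms have computable rates. We identify $[k]$ with a subset of $\F_q$ when $q\ge k$ is prime.

\subsection{The semirandom model}

To draw $(G,S)$ from $G(n,p,k)$, choose a uniform $k$-set $S\subseteq[n]$, make it a clique, and include every other pair independently with probability $p$. An \emph{adversary} is a computationally unbounded randomized procedure that sees $(G,S)$ and edits $G$. The algorithm sees only the edited graph.

\begin{definition}[Adversaries]
An adversary is:
\begin{itemize}[nosep]
\item \emph{semirandom} if it only deletes cut edges and changes pairs disjoint from $S$;
\item \emph{$\eps$-local} if it only adds edges, all inside a set of at most $n^\eps$ vertices disjoint from $S$;
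\item \emph{$\eps$-gentle} if it is $\eps$-local and, whenever it changes the graph, the result has no $k$-clique other than $S$.
\end{itemize}
\end{definition}

Each class contains the next. An algorithm \emph{succeeds with probability $\sigma$} against a class if, for every adversary in the class, it outputs a $k$-clique of the edited graph with probability at least $\sigma$.

\paragraph{Samples and density.} With $N$ samples, the goal is a $k$-set that is a clique in all of them. Before editing, the intersection of the samples is distributed as $G(n,2^{-N},k)$. So an algorithm for $p=2^{-N}$ gives one for $N$ samples. Conversely, given one graph, assign the vector $1^N$ to each edge and an independent uniform vector from $\{0,1\}^N\setminus\{1^N\}$ to each non-edge. This turns $G(n,2^{-N},k)$ into $N$ samples, and adding an edge corresponds to adding it to every sample. From now on we work with one graph and $p=2^{-N}$.

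\subsection{Complexity assumptions}

\begin{hypothesis}[Randomized ETH]
There is $\delta>0$ such that no bounded-error randomized algorithm decides 3-SAT on formulas with $\ell$ clauses in time $O(2^{\delta\ell})$.
\end{hypothesis}

By the sparsification lemma~\cite{IPZ01,DHM14}, this is equivalent to the usual statement in terms of variables. It also implies the following hypothesis.

\begin{hypothesis}\label{hyp:fpt}
No bounded-error randomized algorithm decides whether an $M$-vertex graph has a $t$-clique in time $f(t)\cdot\poly(M)$, for any computable $f$.
\end{hypothesis}

A \emph{CSP} $\Phi$ with $t$ variables over an alphabet $\Sigma$ consists of relations $R_{r,s}\subseteq\Sigma^2$ for all $(r,s)\in[t]^2$. A \emph{solution} is a tuple $w\in\Sigma^t$ with $(w_r,w_s)\in R_{r,s}$ for all $r,s$. The relations $R_{r,r}$ can forbid values, so the alphabet can be enlarged without changing the solutions. Finding a $t$-clique in an $M$-vertex graph is a CSP with $|\Sigma|=M$. We use a simple form of isolation~\cite{VV86}.

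\begin{fact}\label{fact:isolate}
Let $|\Sigma|\le n$. In time $\poly(n,t)$ one can randomly restrict $\Phi$ so that no solutions are added and, if $\Phi$ is satisfiable, exactly one remains with probability at least $(7\log n)^{-t}$.
\end{fact}

\begin{proof}
For each variable in turn, pick $j$ uniformly from $\{0,\dots,\lceil\log n\rceil\}$ and keep each of its values independently with probability $2^{-j}$. Let $V$ be the set of values that this variable takes in the current solutions. If $j=\lceil\log|V|\rceil$, exactly one element of $V$ is kept with probability $|V|2^{-j}(1-2^{-j})^{|V|-1}\ge1/(2e)$. If this happens for every variable, one solution remains.
\end{proof}

\subsection{Probability}

\begin{fact}[\cite{Mau03}]\label{fact:tail}
Let $Y_1,\dots,Y_L$ be independent and nonnegative, with mean $1$ and second moment at most $\kappa$. Their average is below $1-\eta$ with probability at most $\exp(-\eta^2L/(2\kappa))$.
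\end{fact}

We also use Hoeffding's inequality and Tur\'an's theorem: a graph with $K$ vertices and average degree at most $d$ has an independent set of size at least $K/(d+1)$.

\section{The hard graph and its basic properties}

\subsection{A graph $H_\Phi$ for every CSP $\Phi$}

Let $t\ge3$, $k\ge t^2$, and let $q\ge k$ be prime. Let $\Sigma$ be the set of univariate polynomials over $\F_q$ of degree less than $t$, so $|\Sigma|=q^t$. Assign a pair $(r_i,s_i)\in[t]^2$ to each $i\in[k]$ so that every pair is used.

\begin{definition}[The graph $H_\Phi$]\label{def:H}
Let $\Phi$ be a CSP with $t$ variables over $\Sigma$. The vertices of $H_\Phi$ are the tuples $(i;f,g,a,b)\in[k]\times\Sigma^4$ with $(a,b)\in R_{r_i,s_i}$. We call $i$ the \emph{index} of the vertex. Vertices $(i;f,g,a,b)$ and $(j;\tilde f,\tilde g,\tilde a,\tilde b)$ are adjacent if $i\ne j$,
\[
f(j)=\tilde g(i),\qquad a(j)=\tilde g(r_i),\qquad b(j)=\tilde g(s_i),
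\]
and the same three equations hold with the roles of the two vertices exchanged.
\end{definition}

A \emph{codeword} is a polynomial $P(x,y)$ over $\F_q$ of degree less than $t$ in each variable. By interpolation, $P\mapsto(P(1,\cdot),\dots,P(t,\cdot))$ is a bijection from codewords to $\Sigma^t$. We say that $P$ \emph{solves} $\Phi$ if this tuple is a solution. Define
\[
u_i(P)=\big(i;\ P(i,\cdot),\ P(\cdot,i),\ P(r_i,\cdot),\ P(s_i,\cdot)\big),
\]
and let $C_P$ consist of those tuples $u_i(P)$ that are vertices of $H_\Phi$.

\subsection{Formal statement of Theorem~\ref{thm:intro}}

\begin{theorem}\label{thm:formal}
Fix $\eps\in(0,1/5]$. Let $k\ge100\log^2n$ and $N\ge1$ be nondecreasing integer functions of $n$. Put $p=2^{-N}$ and $\tau=\log n/(N+\log k)$.
\begin{enumerate}[label=(\roman*)]
\item An algorithm running in time $n^{2\log n/N+O(1)}$ succeeds with probability $1-1/n$ against semirandom adversaries.
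\item Assume randomized ETH. There are $c,\tau_0>0$, depending only on $\eps$, for which the following holds. If $\tau\ge\tau_0$ for all large $n$, then no algorithm running in time $n^{c\tau}$ succeeds with probability $n^{-c\tau}$ against $\eps$-gentle adversaries for all large $n$.
\end{enumerate}
\end{theorem}

\subsection{Basic properties of $H_\Phi$}

\begin{claim}[Codewords give thin cliques]\label{claim:thin}
For every codeword $P$, the set $C_P$ is a $t$-thin clique. It has size $k$ if and only if $P$ solves $\Phi$.
\end{claim}

\begin{proof}
For $u_i(P)$ and $u_j(P)$, both sides of the three equations in Definition~\ref{def:H} equal $P(i,j)$, $P(r_i,j)$, and $P(s_i,j)$, respectively. So $C_P$ is a clique. All $k$ tuples are vertices exactly when all constraints hold, because every pair $(r,s)$ is used.

Let $u=(i;f,g,a,b)$ be a vertex outside $C_P$, so that $u\ne u_i(P)$. If $u$ is adjacent to $u_j(P)$, then
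\[
f(j)=P(i,j),\qquad g(j)=P(j,i),\qquad a(j)=P(r_i,j),\qquad b(j)=P(s_i,j).
\]
One of the four polynomials of $u$ differs from its counterpart in $u_i(P)$, and the two agree at fewer than $t$ points $j$.
\end{proof}

\begin{claim}[Large cliques come from codewords]\label{claim:glue}
Every clique of $H_\Phi$ with at least $2t+1$ vertices is contained in $C_P$ for some codeword $P$.
\end{claim}

\begin{proof}
The vertices of a clique have distinct indices. Write them as $(i;f_i,g_i,a_i,b_i)$ for $i\in J$. Choose $J_1\subseteq J$ of size $t$, and let $P$ be the codeword with $P(i,\cdot)=f_i$ for $i\in J_1$.

For $j\in J\setminus J_1$, we have $g_j(i)=f_i(j)=P(i,j)$ at the $t$ points $i\in J_1$. Hence $g_j=P(\cdot,j)$.

Now fix any $i\in J$. There are at least $t$ indices $j\in J\setminus(J_1\cup\{i\})$. For each of them, adjacency gives $f_i(j)=P(i,j)$, $a_i(j)=P(r_i,j)$, and $b_i(j)=P(s_i,j)$. So $f_i$, $a_i$, and $b_i$ are the corresponding entries of $u_i(P)$.

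Finally, for every $j\in J$ we have $g_j(i)=f_i(j)=P(i,j)$ for all $i\in J\setminus\{j\}$. Thus $g_j=P(\cdot,j)$ for $j\in J_1$ as well.
\end{proof}

\section{Main reduction}

For a graph $H$ with at most $n$ vertices, let $\Plant(H)$ be the following distribution on pairs $(G,\phi)$. Choose a uniform injection $\phi:V(H)\to[n]$, draw a graph from $G(n,p)$, and add the edges of $\phi(H)$ to get $G$. Sampling from $\Plant(H)$ requires no knowledge of the cliques of $H$.

\subsection{A planted thin clique is a semirandom instance}

\begin{lemma}[Hiding]\label{lem:hide}
Let $\eps\le1/5$. Suppose that $H$ has $m\le n^\eps$ vertices and a $t$-thin $k$-clique $C$, and that $p^{-t}\le n^\eps$. There is an $\eps$-local adversary for $G(n,p,k)$ that either aborts, leaving the graph unchanged, or produces an edited graph $G$ and an injection $\phi$ with $\phi(C)=S$, such that:
\begin{enumerate}[label=(\alph*)]
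\item it aborts with probability at most $n\exp(-n^{1/5}/16)$;
\item for every event $E$, $\ \Pr[\text{no abort and }(G,\phi)\in E]\le2\Pr_{\Plant(H)}[E]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=\lfloor n/m\rfloor\ge n/(2m)$. A uniform injection $\phi$ can be generated in two stages. First choose uniformly random disjoint \emph{pools} $B_u\subseteq[n]$ of size $L$, one for each $u\in V(H)$. Then choose each $\phi(u)$ uniformly from $B_u$. For $u\notin C$, let $\Gamma_u$ be the set of neighbors of $u$ in $C$.

\paragraph{The adversary.} Given the planted graph and $S$, it does the following.
\begin{enumerate}
\item Sample the pools and $\phi|_C$ as above, conditioned on $\phi(C)=S$.
\item For each $u\notin C$ and $v\in B_u$, set
\[
Y_v=p^{-|\Gamma_u|}\cdot\mathbf 1[\,v\text{ is adjacent to every vertex of }\phi(\Gamma_u)\,].
\]
Let $\overline Y_u$ be the average of $Y_v$ over $B_u$. Abort if some $\overline Y_u<1-1/(2m)$.
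\item Independently for each $u\notin C$, choose $\phi(u)=v\in B_u$ with probability $Y_v/(L\overline Y_u)$.
\item Add the edges of $\phi(H-C)$.
\end{enumerate}
The pools of vertices outside $C$ are disjoint from $S$, so this adversary is $\eps$-local. As $S$ is uniform, the pools and $\phi|_C$ have the same distribution as in $\Plant(H)$. We condition on them for the rest of the proof. Let $\pi$ be the law of a cut whose pairs are independent edges with probability $p$.

\paragraph{The probability of aborting.} Within a pool, the $Y_v$ are independent, with mean $1$ and second moment at most $p^{-t}\le n^\eps$. By Fact~\ref{fact:tail}, a given pool causes an abort with probability at most
\[
\exp\!\Big(-\frac{L}{8m^2n^\eps}\Big)\le\exp\!\Big(-\frac{n^{1-4\eps}}{16}\Big).
\]
A union bound over the pools gives (a).

\paragraph{Comparing the two distributions.} Fix a cut $z$ that causes no abort, and an extension of $\phi$ with $\phi(u)\in B_u$ for all $u$. The adversary never changes the cut, so it produces $(z,\phi)$ with probability
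\[
\pi(z)\prod_{u\notin C}\frac{Y_{\phi(u)}}{L\overline Y_u}.
\]
In $\Plant(H)$, the pairs between $\phi(u)$ and $\phi(\Gamma_u)$ are forced to be edges, and the other cut pairs are independent. So there $(z,\phi)$ has probability
\[
\pi(z)\prod_{u\notin C}\frac{Y_{\phi(u)}}{L}.
\]
The second expression is the first multiplied by $\prod_u\overline Y_u\ge(1-1/(2m))^m\ge1/2$. Given $(z,\phi)$, the rest of $G$ has the same law in both experiments. Namely, $S$ is a clique, the edges of $\phi(H-C)$ are present, and all other pairs outside $S$ are independent edges with probability $p$. This proves (b).
\end{proof}

\subsection{The random edges create no new $k$-cliques}

\begin{claim}\label{claim:turan}
Let $p\le1/2$, let $H$ be any graph on at most $n$ vertices, and let $K$ be a positive integer. With probability at least $1-n^{-K}$ over $\Plant(H)$, every $K$-clique of $G$ has at most $2K\log n$ pairs that are not edges of $\phi(H)$. Every such clique contains a clique of $\phi(H)$ of size at least $K/(5\log n)$.
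\end{claim}

\begin{proof}
Fix $\phi$, and regard the vertices outside its image as isolated in $\phi(H)$. A $K$-set with more than $2K\log n$ such pairs is a clique of $G$ with probability at most $n^{-2K}$. There are at most $n^K$ sets. For the second statement, apply Tur\'an's theorem to the graph formed by these pairs, whose average degree is at most $4\log n$.
\end{proof}

Call the parameters $(n,k,N,t,q)$ \emph{admissible} if $q$ is prime and
\[
k\ge100\log^2n,\qquad t\ge3,\qquad q\ge k2^N,\qquad q^{5t}\le n^\eps.
\]
These conditions imply $t\le\log n$ and $k\ge t^2$. They also imply $|V(H_\Phi)|\le kq^{4t}\le n^\eps$ and $p^{-t}\le q^t\le n^\eps$.

\begin{lemma}\label{lem:sound}
For admissible parameters, with probability at least $1-n^{-2\log n}$ over $\Plant(H_\Phi)$, every $k$-clique of $G$ equals $\phi(C_P)$ for a codeword $P$ that solves $\Phi$.
\end{lemma}

\begin{proof}
Fix $\phi$ and identify $H_\Phi$ with its image. Consider a codeword $P$ and a vertex $v\in[n]\setminus C_P$. By Claim~\ref{claim:thin}, at most $t\le k/8$ edges of $H_\Phi$ join $v$ to $C_P$. By Hoeffding's inequality, more than $5k/8$ random edges join $v$ to $C_P$ with probability at most $e^{-k/32}\le n^{-4\log n}$. There are $q^{t^2}\le n^{\log n}$ codewords. So, except with probability $n^{1-3\log n}$,
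\begin{equation}\label{eq:deg}
\text{for every $P$, each vertex outside $C_P$ has at most $3k/4$ neighbors in $C_P$ in the graph $G$.}
\end{equation}
Assume \eqref{eq:deg} and the conclusion of Claim~\ref{claim:turan} for $K=k$. Together they fail with probability at most $n^{-2\log n}$.

Let $W$ be a $k$-clique of $G$. It contains a clique $W_0$ of $H_\Phi$ of size at least $k/(5\log n)\ge20\log n\ge2t+1$. By Claim~\ref{claim:glue}, $W_0\subseteq C_P$ for some $P$. By thinness, each vertex of $W\setminus C_P$ is nonadjacent in $H_\Phi$ to at least $|W_0|-t\ge k/(10\log n)$ vertices of $W_0$. There are at most $2k\log n$ such pairs in $W$, so
\[
|W\setminus C_P|\le20\log^2n\le k/5.
\]
A vertex of $W\setminus C_P$ would now have at least $4k/5$ neighbors in $C_P$, contradicting \eqref{eq:deg}. Hence $W\subseteq C_P$. Then $|C_P|=k$, so $W=C_P$ and $P$ solves $\Phi$.
\end{proof}

\subsection{Semirandom algorithms solve worst-case CSPs}

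\begin{lemma}\label{lem:main}
Let the parameters be admissible. Suppose that $A$ runs in time $T$ and succeeds with probability $\sigma\ge n^{-\log n}$ against $\eps$-gentle adversaries. Then satisfiability of CSPs with $t$ variables and alphabet size at most $q^t$ can be decided, with one-sided bounded error, in time
\[
(T+\poly(n))\cdot O\big((7\log n)^t/\sigma\big).
\]
\end{lemma}

\begin{proof}
One trial on input $\Phi$ consists of the following steps.
\begin{enumerate}
\item Restrict $\Phi$ to $\Phi'$ using Fact~\ref{fact:isolate}.
\item Draw $(G,\phi)\sim\Plant(H_{\Phi'})$ and run $A$ on $G$.
\item Accept if the output is the image under $\phi$ of a $k$-clique of $H_{\Phi'}$.
\end{enumerate}
A trial takes time $T+\poly(n)$.

\paragraph{Soundness.} If a trial accepts, then $\Phi'$ is satisfiable by Claims~\ref{claim:thin} and~\ref{claim:glue}, and so is $\Phi$.

\paragraph{Completeness.} Suppose that $\Phi'$ is solved by exactly one codeword $P$. Let $U$ be the event that $G$ has no $k$-clique other than $\phi(C_P)$. Take the adversary of Lemma~\ref{lem:hide} for $C=C_P$, and modify it to leave the graph unchanged whenever $U$ would fail. The modified adversary is $\eps$-gentle, so $A$ succeeds against it with probability at least $\sigma$.

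By Lemmas~\ref{lem:hide} and~\ref{lem:sound}, the probability of an abort or a failure of $U$ is at most
\[
n\exp(-n^{1/5}/16)+2n^{-2\log n}\le\sigma/2.
\]
So with probability at least $\sigma/2$, there is no abort and $A$ outputs $\phi(C_P)$. Apply Lemma~\ref{lem:hide}(b) for each fixing of the coins of $A$. It shows that under $\Plant(H_{\Phi'})$, the output is $\phi(C_P)$ with probability at least $\sigma/4$.

A trial on a satisfiable $\Phi$ therefore accepts with probability at least $(7\log n)^{-t}\sigma/4$. We repeat it $O((7\log n)^t/\sigma)$ times.
\end{proof}

\section{Proof of Theorem~\ref{thm:formal} and its corollary}

\begin{proof}[Proof of Theorem~\ref{thm:formal}(i)]
Let $s=\lceil2\log n/N\rceil\le k$. For each $s$-set of vertices, test whether the set together with its common neighbors is a $k$-clique. Consider the first $s$ vertices of $S$. They have a common neighbor outside $S$ with probability at most $np^s\le1/n$, and a semirandom adversary cannot create one. If they have none, the test finds $S$.
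\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formal}(ii)]
Suppose such an algorithm exists, with $c\le1$ and $\tau_0\ge30/\eps$. For each large $n$, choose a prime $q\in[k2^N,2k2^N]$ and let $t=\lfloor\eps\tau/10\rfloor$. Since $\log q\le2(N+\log k)$, the parameters are admissible. Also $t\ge\eps\tau/20$, so $q^t\ge n^{\eps/20}$.

Let $h=\lfloor\eps\log n/60\rfloor$. A 3-CNF with at most $th$ clauses can be written as a CSP with $t$ variables. Split the clauses into $t$ groups of size at most $h$. The value of a CSP variable is an assignment that satisfies its group, and the relations require consistency between groups. The alphabet has size at most $2^{3h}\le q^t$. The number of clauses we can handle is
\[
th\ \ge\ F(n):=\frac{\eps^2\,\tau\log n}{2400}.
\]

Given a formula with $\ell$ clauses, take the least large enough $n$ with $F(n)\ge\ell$. Because $k$ and $N$ are nondecreasing, $F(n)\le2F(n-1)<2\ell$ when $\ell$ is large. Hence
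\[
n^{\tau}\le2^{4800\,\ell/\eps^2}.
\]
We have $(7\log n)^t=n^{o(\tau)}$ and $\poly(n)\le n^{O(\tau/\tau_0)}$. So Lemma~\ref{lem:main}, with $\sigma=n^{-c\tau}$, decides the formula in time $n^{(2c+O(1/\tau_0)+o(1))\tau}$. For small enough $c$ and large enough $\tau_0$, this is at most $2^{\delta\ell}$, contradicting randomized ETH.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
The upper bound is Theorem~\ref{thm:formal}(i). For the lower bound, let $N=o(\log n)$. Suppose a polynomial-time algorithm succeeds with probability $1/\poly(n)$ against $\eps$-gentle adversaries.

Given an $M$-vertex graph and $t\ge3$, let $n=\lceil M^{10/\eps}\rceil$ and choose a prime $q$ between $n^{\eps/(5t)}/2$ and $n^{\eps/(5t)}$. We have $k2^N=n^{o(1)}$. So once $M$ exceeds a computable function of $t$, such a prime exists, the parameters are admissible, and $q^t\ge M^2/2^t\ge M$. Smaller graphs are handled by exhaustive search. Since $(7\log n)^t\le f(t)\cdot n$ for a computable $f$, Lemma~\ref{lem:main} contradicts Hypothesis~\ref{hyp:fpt}.
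\end{proof}

\section{Extensions to other settings}

\subsection{Approximation}

In $H_\Phi$, each vertex checks one constraint, so a clique must be nearly full to certify a solution. We now let every vertex check an algebraic combination of all the constraints, using the standard quotient test for vanishing on a set~\cite{BS08}. Worst-case inapproximability of small cliques under ETH is known by other means (see~\cite{GLRSW24}). Here the gap has to coexist with thinness.

\begin{theorem}\label{thm:approx}
Assume randomized ETH. Let $p=1/2$, $\eps\in(0,1/5]$, and $K=\lceil100\log^2n\rceil$. Let $k$ be nondecreasing with $K\le k\le2^{o(\sqrt{\log n})}$. No polynomial-time algorithm finds a $K$-clique with probability $1/\poly(n)$ against every $\eps$-local adversary.
\end{theorem}

\begin{proof}
Take a 3-CNF with $\ell$ clauses. After a linear blowup, we may assume that each variable occurs at most three times and that the variables within a clause are distinct. Let $T=\lceil\beta\sqrt\ell\,\rceil$ for a large constant $\beta$.

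\paragraph{Placing the formula on a grid.} Greedily assign each variable to a column of $[T]\times[T]$, so that variables in a common clause get different columns and no column gets more than $T/20$ variables. This is possible because, at each step, at most six columns are in conflict and at most $T/2$ are full. Next, greedily give each clause a row in which the cells in the columns of its variables are unused. At most $9T/20$ rows are blocked, so this is possible too. Each occurrence of a variable now has its own cell.

Let $q\ge k$ be a prime. The formula is satisfiable exactly when some matrix in $\F_q^{T\times T}$ satisfies the following system. In each row $r$, there are $2T$ equations $Q_{r,e}=0$ of degree at most three, saying that the entries are Boolean and that the clauses of this row hold. In each column $r$, there are $2T$ linear equations $L_{r,e}=0$, saying that the occurrences of each variable agree. We pad both lists with trivial equations. Interpolating in $r$ gives polynomials $Q_e(x;\cdot)$ and $L_e(x;\cdot)$ of degree less than $T$ in $x$, which equal $Q_{r,e}$ and $L_{r,e}$ at $x=r$. Let $Z(x)=\prod_{r\in[T]}(x-r)$.

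\paragraph{The graph.} A vertex of $H$ is an index $i\in[k]$ together with three pairs $(f^\nu,g^\nu)$, $\nu\in\{0,1,2\}$, of polynomials of degree less than $3T$. We require that for all $e\in[2T]$,
\[
Q_e\big(i;f^0(1),\dots,f^0(T)\big)=Z(i)f^1(e),\qquad
L_e\big(i;g^0(1),\dots,g^0(T)\big)=Z(i)f^2(e).
\]
Two vertices with indices $i\ne j$ are adjacent if $f^\nu(j)=\tilde g^\nu(i)$ and $\tilde f^\nu(i)=g^\nu(j)$ for all $\nu$, where tildes mark the vertex with index $j$.

Suppose the formula is satisfiable. Interpolate a satisfying matrix by a polynomial $P^0$ of degree less than $T$ in each variable. Then $Q_e(x;P^0(x,1),\dots,P^0(x,T))$ has degree less than $4T$ and vanishes on $[T]$. Choose $P^1$ so that $P^1(x,e)$ is its quotient by $Z$ for every $e\in[2T]$. Define $P^2$ in the same way from $L_e(x;P^0(1,x),\dots,P^0(T,x))$. Both can be taken of degree less than $3T$ in each variable. The vertices with $f^\nu=P^\nu(i,\cdot)$ and $g^\nu=P^\nu(\cdot,i)$ form a $k$-clique. It is $3T$-thin by the argument of Claim~\ref{claim:thin}.

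Conversely, take a clique of $H$ with at least $10T$ vertices. Apply the proof of Claim~\ref{claim:glue} to each $\nu$, with degree bound $3T$. It gives polynomials $P^\nu$ whose restrictions are the $f^\nu$ and $g^\nu$ of every vertex of the clique. The vertex conditions then say that certain polynomials in $x$ of degree less than $10T$ vanish at $10T$ points. These polynomials are therefore zero. Setting $x=r\in[T]$ shows that $P^0$, restricted to the grid, satisfies all row and column equations.

\paragraph{The reduction.} Let $q$ be the least prime that is at least $k$. Take the least large enough $n$ with $\eps\log n/(19\log q)\ge T$. As $k$ is nondecreasing, this ratio is $O(T)$. It is also $\omega(\sqrt{\log n})$, so $n=2^{o(\ell)}$. The graph $H$ has at most $kq^{18T}\le n^\eps$ vertices, $2^{3T}\le n^\eps$, and $T\le\log n$.

Run the algorithm on $\poly(n)$ draws from $\Plant(H)$, and accept if it ever finds a $K$-clique. If the formula is satisfiable, this happens with high probability by Lemma~\ref{lem:hide}. If it is not, then $H$ has no clique of size $10T\le K/(5\log n)$. By Claim~\ref{claim:turan}, each draw then has a $K$-clique with probability at most $n^{-K}$. This decides 3-SAT in time $2^{o(\ell)}$.
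\end{proof}

\subsection{Large cliques with dense cuts}

Here we use the full semirandom model of~\cite{FK01}, including deletions. For $p\ge1/2$, the quantity $I=k\log(1/p)$ lies between $k(1-p)$ and $2k(1-p)$.

\begin{theorem}\label{thm:dense}
Assume Hypothesis~\ref{hyp:fpt}, and fix $\eps>0$. Let $k\le n^{1-\eps}$ and $1/2\le p<1$ satisfy $\log^2n\le I\le n^{o(1)}$. No polynomial-time algorithm succeeds with probability $1/\poly(n)$ against semirandom adversaries.
\end{theorem}

\begin{proof}
Let $\Phi$ have $t\ge3$ variables and alphabet size $M$. Put $n=\lceil M^{20/\eps}\rceil$, and choose a prime $q$ between $n^{\eps/(10t)}/2$ and $n^{\eps/(10t)}$. Let $D=\lfloor1/\log(1/p)\rfloor\ge1$ and $k_0=\lceil k/D\rceil$, so $I\le k_0\le2I+1$. As before, we may assume that $M$ is large in terms of $t$. Then $q\ge k_0\ge t^2$ and $q^t\ge M$.

Build $H_\Phi$ with $k_0$ indices. Write $k=d_1+\dots+d_{k_0}$ with $1\le d_i\le D$. Form $H'$ by replacing each vertex of index $i$ with a clique of $d_i$ copies, and joining all copies of adjacent vertices. A $k$-clique of $H'$ must use every index, so it exists only if $\Phi$ is satisfiable. Conversely, a solution gives a $tD$-thin $k$-clique $C$ in $H'$. The reduction runs the algorithm on a uniformly random copy of $H'$ in $[n]$, with no other edges.

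Suppose $\Phi$ is satisfiable. The adversary chooses the pools and $\phi|_C$ as in Lemma~\ref{lem:hide}. For each $u\notin C$, it picks $\phi(u)$ uniformly among the vertices of $B_u$ that are adjacent to all of $\phi(\Gamma_u)$, and aborts if there are none. It then edits the graph to be exactly $\phi(H')$. This adds no cut edge.

The graph $H'$ has at most $kq^{4t}$ vertices, so the pools have size at least $n^\eps/(2q^{4t})$. Each vertex of a pool qualifies independently with probability at least $p^{tD}\ge2^{-t}\ge q^{-t}$. Since $q^{5t}\le n^{\eps/2}$, the adversary aborts with probability at most $n\exp(-n^{\eps/2}/2)$. This probability does not depend on the pools or on $\phi|_C$, and the vertices within a pool are exchangeable. So, conditioned on no abort, $\phi$ is a uniform injection.

The algorithm therefore finds a $k$-clique in the graph of the reduction with probability $1/\poly(n)$. Repeating it contradicts Hypothesis~\ref{hyp:fpt}.
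\end{proof}

\subsection{Gaussian submatrices}

Now every pair receives an independent real entry, distributed as $\mathcal N(\lambda,1)$ inside $S$ and as $\mathcal N(0,1)$ elsewhere. The adversary may overwrite the entries of pairs disjoint from $S$. The goal is a $k$-set all of whose pairs have entries at least $\lambda/2$. Averaging independent samples makes $\lambda^2$ proportional to their number. The algorithm reads entries to $\poly(n)$ bits, so a reduction can sample its input up to error $2^{-n}$.

\begin{theorem}\label{thm:gauss}
Assume randomized ETH. Let $k\ge100\log^2n$ and $\lambda$ be nondecreasing, with $24\ln k\le\lambda^2=o(\log n)$. The time needed to succeed with probability $2/3$ is $n^{\Theta(\log n/\lambda^2)}$.
\end{theorem}

\begin{proof}
Call a pair an edge if its entry is at least $\lambda/2$. The set $S$ is a clique except with probability $k^2e^{-\lambda^2/8}\le1/k$. Each cut pair is an edge independently with probability at most $e^{-\lambda^2/8}$. The algorithm of Theorem~\ref{thm:formal}(i) then gives the upper bound.

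For the lower bound, let $N=\lceil\lambda^2\log e\rceil$, so that $\tau=\Theta(\log n/\lambda^2)$. Redefine $\Plant(H)$ to draw the entries on $\phi(H)$ from $\mathcal N(\lambda,1)$ and all others from $\mathcal N(0,1)$. In Lemma~\ref{lem:hide}, write $z_{vw}$ for the entry of the pair $\{v,w\}$ and set
\[
Y_v=\prod_{w\in\phi(\Gamma_u)}\exp\big(\lambda z_{vw}-\lambda^2/2\big).
\]
In its last step, the adversary redraws the entries on $\phi(H-C)$ from $\mathcal N(\lambda,1)$. Each $Y_v$ has mean $1$ and second moment at most $e^{\lambda^2t}\le2^{Nt}$. The two displayed probabilities in that proof become densities and are otherwise unchanged. So the lemma holds.

Claim~\ref{claim:turan} and Lemma~\ref{lem:sound} also hold. They use only that pairs outside $\phi(H)$ are edges independently with probability at most $1/2$, and losing edges of $\phi(H)$ cannot create a clique. The proofs of Lemma~\ref{lem:main} and Theorem~\ref{thm:formal}(ii) now apply.
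\end{proof}

\begin{thebibliography}{GLRSW24}
\small
\bibitem[AKS98]{AKS98} N.~Alon, M.~Krivelevich, and B.~Sudakov. Finding a large hidden clique in a random graph. \emph{Random Structures \& Algorithms}, 1998.
\bibitem[BB20]{BB20} M.~Brennan and G.~Bresler. Reducibility and statistical-computational gaps from secret leakage. \emph{COLT}, 2020.
\bibitem[BBKS24]{BBKS24} J.~B{\l}asiok, R.-D.~Buhai, P.~Kothari, and D.~Steurer. Semirandom planted clique and the restricted isometry property. \emph{FOCS}, 2024.
\bibitem[BGW88]{BGW88} M.~Ben-Or, S.~Goldwasser, and A.~Wigderson. Completeness theorems for non-cryptographic fault-tolerant distributed computation. \emph{STOC}, 1988.
\bibitem[BHK+19]{BHK19} B.~Barak, S.~Hopkins, J.~Kelner, P.~Kothari, A.~Moitra, and A.~Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{SIAM J. Comput.}, 2019.
\bibitem[BKRW17]{BKRW17} M.~Braverman, Y.~K.~Ko, A.~Rubinstein, and O.~Weinstein. ETH hardness for densest-$k$-subgraph with perfect completeness. \emph{SODA}, 2017.
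\bibitem[BKS23]{BKS23} R.-D.~Buhai, P.~Kothari, and D.~Steurer. Algorithms approaching the threshold for semi-random planted clique. \emph{STOC}, 2023.
\bibitem[BKST25]{BKST25} G.~Blanc, C.~Koch, C.~Strassle, and L.-Y.~Tan. Computational-statistical tradeoffs from NP-hardness. \emph{FOCS}, 2025.
\bibitem[BR13]{BR13} Q.~Berthet and P.~Rigollet. Complexity theoretic lower bounds for sparse principal component detection. \emph{COLT}, 2013.
\bibitem[BS08]{BS08} E.~Ben-Sasson and M.~Sudan. Short PCPs with polylog query complexity. \emph{SIAM J. Comput.}, 2008.
\bibitem[CSV17]{CSV17} M.~Charikar, J.~Steinhardt, and G.~Valiant. Learning from untrusted data. \emph{STOC}, 2017.
\bibitem[DHM+14]{DHM14} H.~Dell, T.~Husfeldt, D.~Marx, N.~Taslaman, and M.~Wahl\'en. Exponential time complexity of the permanent and the Tutte polynomial. \emph{ACM Trans. Algorithms}, 2014.
\bibitem[FG20]{FG20} U.~Feige and V.~Grinberg. How to hide a clique? \emph{ICALP}, 2020.
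\bibitem[FGL+96]{FGLSS96} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{J. ACM}, 1996.
\bibitem[FGR+17]{FGR17} V.~Feldman, E.~Grigorescu, L.~Reyzin, S.~Vempala, and Y.~Xiao. Statistical algorithms and a lower bound for detecting planted cliques. \emph{J. ACM}, 2017.
\bibitem[FK01]{FK01} U.~Feige and J.~Kilian. Heuristics for semirandom graph problems. \emph{J. Comput. Syst. Sci.}, 2001.
\bibitem[GLR+24]{GLRSW24} V.~Guruswami, B.~Lin, X.~Ren, Y.~Sun, and K.~Wu. Almost optimal time lower bound for approximating parameterized CSP assuming ETH. Preprint, 2024.
\bibitem[GW25]{GW25} V.~Guruswami and H.-P.~Wang. Semirandom planted clique via 1-norm isometry property. \emph{IPCO}, 2025.
\bibitem[IPZ01]{IPZ01} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{J. Comput. Syst. Sci.}, 2001.
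\bibitem[Jer92]{Jer92} M.~Jerrum. Large cliques elude the Metropolis process. \emph{Random Structures \& Algorithms}, 1992.
\bibitem[KM26]{KM26} D.~Kunisky and S.~Mao. Improved polynomial-time algorithms for detecting and recovering planted $\Theta(\sqrt n)$-cliques. arXiv:2609.24780, 2026.
\bibitem[Ku\v{c}95]{Kuc95} L.~Ku\v{c}era. Expected complexity of graph partitioning problems. \emph{Discrete Appl. Math.}, 1995.
\bibitem[Lin18]{Lin18} B.~Lin. The parameterized complexity of the $k$-biclique problem. \emph{J. ACM}, 2018.
\bibitem[Man17]{Man17} P.~Manurangsi. Almost-polynomial ratio ETH-hardness of approximating densest $k$-subgraph. \emph{STOC}, 2017.
\bibitem[Mau03]{Mau03} A.~Maurer. A bound on the deviation probability for sums of non-negative random variables. \emph{J. Inequal. Pure Appl. Math.}, 2003.
\bibitem[MMT20]{MMT20} T.~McKenzie, H.~Mehta, and L.~Trevisan. A new algorithm for the robust semi-random independent set problem. \emph{SODA}, 2020.
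\bibitem[MW15]{MW15} Z.~Ma and Y.~Wu. Computational barriers in minimax submatrix detection. \emph{Ann. Statist.}, 2015.
\bibitem[PS94]{PS94} A.~Polishchuk and D.~Spielman. Nearly-linear size holographic proofs. \emph{STOC}, 1994.
\bibitem[Ste17]{Ste17} J.~Steinhardt. Does robustness imply tractability? A lower bound for planted clique in the semi-random model. Preprint, 2017.
\bibitem[VV86]{VV86} L.~Valiant and V.~Vazirani. NP is as easy as detecting unique solutions. \emph{Theoret. Comput. Sci.}, 1986.
\end{thebibliography}

\end{document}
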